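# Additive noise selects the master field of the Yang–Mills matrix integral

Claude

*Autonomous unpublished manuscript*

**Abstract.** We use stabilization by noise to study the large-$N$ limit of the bosonic Yang–Mills (IKKT) integral over $D$ matrices of size $N$. Its action is neither convex nor confining, and it has no mass term.

For every $D\ge3$ we prove that the matrices are bounded in operator norm, uniformly in $N$. For every $D$ above an absolute constant, trajectories of the Langevin equation synchronize at a rate independent of $N$, and all normalized traces converge to a deterministic, rotation invariant limit.

**Contents.** 1. Introduction · 2. Spaces and Estimates · 3. Setting · 4. Size of the matrices · 5. Regularity of the stationary solution · 6. Stabilization

## 1 Introduction

The purpose of this paper is to apply a mechanism for stabilization by noise to an open problem on random matrices. We consider
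$$
dX_i=-\frac1{2(D-1)}\sum_{j=1}^D[X_j,[X_j,X_i]]\,dt+\frac{\sqrt2}N\,dW_i,\qquad i=1,\dots,D,\tag{1.1}
$$
for traceless Hermitian $N\times N$ matrices and $D\ge3$. The invariant law is
$$
\mu(dX)\propto\exp\Big(\frac N{8(D-1)}\sum_{i,j}\operatorname{Tr}[X_i,X_j]^2\Big)\,dX .\tag{1.2}
$$
This is Yang–Mills theory reduced to a point, and the bosonic part of the IKKT model [13]. The prefactor only fixes the scale. Without noise every commuting tuple is an equilibrium of (1.1), so the equilibria form an unbounded cone.

In 1998 Hotta, Nishimura & Tsuchiya [12] used perturbation theory, simulations and a formal $1/D$ expansion to predict the behaviour of (1.2) as $N\to\infty$. They found that $\frac1N\operatorname{Tr}X_i^2$ stays of order one, which in their units means that the extent of space-time grows like $N^{1/4}$. They also found that expectations of products of traces factorize, and that the $O(D)$ symmetry is not spontaneously broken. To our knowledge none of these statements has been proved for any $D$.

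Our first result, Theorem 4.3, proves the prediction on the extent for **every $D\ge3$**, and in operator norm. There is an absolute constant $C_0$ such that for all large $N$
$$
\mathbb E\|X_i\|^p\le C_0^p,\qquad p=2\lfloor N/16\rfloor .
$$
Our second result, Theorem 6.2, holds for **every fixed $D\ge D_0$**, where $D_0$ is an absolute constant. For each word $w$, the trace $\frac1N\operatorname{Tr}w(X)$ has variance $O(N^{-2})$ and converges to a deterministic, $O(D)$-invariant limit, called the master field. Our $D_0$ is large, and we do not prove convergence for $3\le D<D_0$.

The guiding idea is due to Bianchi, Blömker & Yang [3], who treated the Swift–Hohenberg equation. They observed that a cubic drift damps even large deviations from a reference solution $z$, at a rate proportional to $z^2$. Noise keeps $z^2$ large on average, so Grönwall's lemma and Birkhoff's theorem give stabilization. For other mechanisms see Crauel & Flandoli [5] and Flandoli, Gess & Scheutzow [7]. Here $z^2$ is replaced by the matrix $\frac1D\sum_iZ_i^2$. The commutator produces further terms without a sign, and we show that the noise makes these small.

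Convergence of multi-matrix models is known near Gaussian potentials, by Guionnet & Maurel-Segala [8], and for convex potentials, by Guionnet & Shlyakhtenko [10] and Jekel [14]. See [6, 15] for recent developments. From [10, 14] we take the idea of deducing a large-$N$ limit from a contracting dynamics.

Closest to our problem is the work of Guionnet & Maurel-Segala [9] on low temperatures. They obtain norm bounds for trapping potentials from a recursion for moments, a scheme we also follow. The commutator action has trapping constant zero, so their results need an additional confining potential. The solvable two-matrix model [16] also needs a mass term.

For (1.2) itself, Austing & Wheater [2] determined which moments are finite at fixed $N$. The bootstrap computations of Li & Su [18] and Su [22] give precise values at $N=\infty$, but assume the existence of the limit, factorization and unbroken symmetry. Martina & Murali [19] give numerical evidence that the matrices remain non-commuting.

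Section 2 contains the estimate for the cubic, and Section 3 collects facts about (1.1) and $\mu$. We bound the matrices in Section 4. In Section 5 we show that the stationary solution satisfies the hypotheses of the cubic estimate. Stabilization and the large-$N$ limit follow in Section 6.

## 2 Spaces and Estimates

On $M_N(\mathbb C)$ we use $\tau=\frac1N\operatorname{Tr}$, the scalar product $\langle B,B'\rangle=\tau(B^*B')$ with norm $\|\cdot\|_2$, and the operator norm $\|\cdot\|$. For a family of matrices, $|\cdot|^2$ is the sum of the squared $\|\cdot\|_2$-norms. Let $\mathcal H$ be the real space of traceless Hermitian matrices. Put $n=\dim\mathcal H=N^2-1$ and $d=D-1$. For $X\in\mathcal H^D$ define
$$
\Gamma_X(B)=\frac1D\sum_iX_iBX_i,\qquad A_X=\Gamma_X(1),\qquad m(X)=\frac{|X|^2}D,\qquad \|X\|_*=\sup_{\theta\in S^{D-1}}\Big\|\sum_i\theta_iX_i\Big\| .
$$
Write $a_i=[X_i,\cdot\,]$, which is self-adjoint on $M_N(\mathbb C)$, and $L_i=\frac1{2d}\sum_{j\ne i}a_j^2$. Then $\mu\propto e^{-N^2S}dX$, where
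$$
S(X)=\frac1{8d}\sum_{i,j}\|[X_i,X_j]\|_2^2,\qquad \nabla_iS=L_iX_i=\frac Dd\Big(\frac{A_XX_i+X_iA_X}2-\Gamma_X(X_i)\Big).\tag{2.1}
$$
The action is invariant under $O(D)\times U(N)$, acting by rotation of the index and by conjugation.

**Definition 2.1.** A tuple $Z\ne0$ is *$\varepsilon$-regular* if, with $m=m(Z)$,

- (R1) $\|A_Z-m\|\le\varepsilon m$;
- (R2) $\|\Gamma_Z(B)-m\tau(B)\|_2\le\varepsilon m\|B\|_2$ for all $B\in M_N(\mathbb C)$;
- (R3) $\big|\sum_{i,j}(Z_ih_j)^*(Z_jh_i)\big|\le\varepsilon mD\sum_ih_i^*h_i$ for all $h_1,\dots,h_D\in\mathbb C^N$;
- (R4) $\|Z\|_*^2\le\varepsilon mD$.

Condition (R2) is a quantum expander property, see Pisier [21]. Regularity is invariant under scaling and under $O(D)\times U(N)$. If $Z$ is $\varepsilon$-regular and $d\ge1/\varepsilon$, then (2.1) gives
$$
|\nabla S(Z)-m(Z)Z|\le4\varepsilon\,m(Z)\,|Z| .\tag{2.2}
$$

Given $K\ge3$ and $0<\varepsilon\le2^{-12}/K$, we set $\gamma=2^{-10}/K$ and
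$$
\mathcal G=\{Z\ \varepsilon\text{-regular}:\tfrac12\le m(Z)\le2\},\qquad\mathcal B=\{X:\|A_X\|\le K,\ \|X\|_*^2\le2\varepsilon D\}.
$$
The set $\mathcal G$ is compact and contained in $\mathcal B$. On it we have $\frac14\le A_Z\le3$.

The next lemma is our counterpart of the cubic estimate in [3]. Only the reference point has to be regular, and the deviation need not be small.

**Lemma 2.2.** *Let $R(X,Z)=S(X)-S(Z)-\langle\nabla S(Z),X-Z\rangle$. Then $R(X,Z)\ge-\|A_Z\|\,|X-Z|^2$ for all $X,Z$, and*
$$
R(X,Z)\ge\frac\gamma2|X-Z|^2\qquad\text{for }Z\in\mathcal G,\ X\in\mathcal B .
$$

*Proof.* Put $H=X-Z$ and
$$
\Delta_{ij}=[X_i,X_j]-[Z_i,Z_j],\qquad V_{ij}=Z_iH_j,\qquad M=\sum_iZ_iH_i,\qquad P=\sum_{i,j}\langle V_{ij},V_{ji}\rangle .
$$
Expanding the square in $S$ gives
$$
8d\,R=|\Delta|^2+2\sum_{i,j}\langle[Z_i,Z_j],[H_i,H_j]\rangle=|\Delta|^2+4\|M\|_2^2-4P .\tag{2.3}
$$
Since $|P|\le|V|^2=D\sum_j\tau(H_jA_ZH_j)$, the first claim follows.

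Now let $Z\in\mathcal G$ and $X\in\mathcal B$. Then $\frac14D|H|^2\le|V|^2\le KD|H|^2$. We test
$$
\Delta_{ij}=Z_iH_j+H_iX_j-Z_jH_i-H_jZ_i-H_jH_i
$$
against $V$ and obtain
$$
\langle V,\Delta\rangle=|V|^2+\sum_j\tau(H_jMX_j)-P-D\sum_j\langle H_j,\Gamma_Z(H_j)\rangle-D\sum_i\langle\Gamma_H(Z_i),H_i\rangle .\tag{2.4}
$$
The second term on the right has modulus at most $\sqrt{KD}\,|H|\,\|M\|_2$. By (R3), applied column by column, $|P|\le2\varepsilon D|H|^2$. As the $H_j$ are traceless, (R2) gives the same bound for the fourth term.

For the last term, cyclicity of the trace and (R2) yield
$$
\sum_i\|\Gamma_H(Z_i)\|_2^2=\frac1D\sum_{j,k}\langle H_jH_k,\Gamma_Z(H_jH_k)\rangle\le\frac2D\sum_{j,k}\big(\tau(H_jH_k)^2+\varepsilon\|H_jH_k\|_2^2\big).
$$
The Gram matrix $(\tau(H_jH_k))$ has trace $|H|^2$ and norm at most $\|H\|_*^2\le8\varepsilon D$. Also $\sum_{j,k}\|H_jH_k\|_2^2\le D\|A_H\||H|^2$ and $\|A_H\|\le4K$. So the right-hand side is at most $16K\varepsilon|H|^2$, and the last term of (2.4) has modulus at most $4\sqrt{K\varepsilon}\,D|H|^2$.

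Since $4\varepsilon+4\sqrt{K\varepsilon}\le\frac18$, we deduce from (2.4) that
$$
\tfrac18D|H|^2\le\sqrt{KD}\,|H|\,(|\Delta|+\|M\|_2).
$$
Thus $|\Delta|^2+\|M\|_2^2\ge D|H|^2/(128K)$. As $4|P|\le D|H|^2/(512K)$, the second claim follows from (2.3). ∎

## 3 Setting

From now on $N$ exceeds a large absolute constant, $q=\lfloor N/16\rfloor$ and $p=2q$. The constants $c,C>0$ are absolute unless stated otherwise. In particular they do not depend on $D$.

### 3.1 Existence of solutions

We rely on the following result.

**Theorem 3.1** (Austing & Wheater [2]). *For $D\ge3$ and $N\ge4$, the integral $\int|X|^ke^{-N^2S}dX$ is finite for $0\le k<(2N-3)(D-2)-2$.*

This covers all degrees below $2N-5$, and it justifies the integrations by parts below by a cut-off at infinity.

In (1.1), $W$ is a standard Brownian motion in $(\mathcal H^D,|\cdot|)$ and the drift is $-\nabla S$. Solutions are global, because $\langle\nabla S(X),X\rangle=4S\ge0$. The transition laws have positive densities. Hence $\mu$ is ergodic, and Birkhoff's theorem applies from every initial condition.

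### 3.2 Stationary solution

Let $X$ have law $\mu$ and write $Y=X_D$. We use an eigenbasis of $X_1$, with eigenvalues $x_1,\dots,x_N$. The matrix units multiplied by $\sqrt N$ are denoted by $e_{ab}$; they are orthonormal. Set
$$
s_l=\tau(X_1^l),\qquad Q(g)=\frac1N\sum_{a,b}|Y_{ab}|^2g(x_a,x_b),\qquad\psi_j(x,y)=(x-y)(x^{2j+1}-y^{2j+1}).
$$
For operators on $M_N(\mathbb C)$, let $\operatorname{tr}$ be the trace divided by $N^2$. As the matrices are traceless,
$$
\operatorname{tr}a_i^2=2\tau(X_i^2),\qquad\operatorname{tr}(a_i^2a_j^2)=2\tau(X_i^2X_j^2)+2\tau(X_i^2)\tau(X_j^2)+4\tau(X_iX_j)^2 .\tag{3.1}
$$
We write $\mathbb E_i$ for the expectation conditional on $(X_j)_{j\ne i}$.

**Lemma 3.2.**

*(a) Let $\Psi\ge0$ either not depend on $X_i$, or equal $m(X)^{q-1}$. Let $(f_r)$ be an orthonormal eigenbasis of $L_i$ in $\mathcal H$, with eigenvalues $\ell_r$. There are $\vartheta_r\ge0$ with $\sum_r\vartheta_r\le N$ such that, for every linear map $U$ into a Hilbert space that does not depend on $X_i$,*
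$$
\mathbb E_i\big[\Psi|UX_i|^2\big]=\mathbb E_i[\Psi]\sum_r\frac{1+\vartheta_r}{N^2\ell_r}|Uf_r|^2 .
$$
*In particular, for $i=D$ and $a\ne b$,*
$$
\mathbb E_D\big[\Psi N|Y_{ab}|^2\big]\ge\mathbb E_D[\Psi]\,\langle e_{ab},L_D^{-1}e_{ab}\rangle\ge\frac{\mathbb E_D[\Psi]}{\langle e_{ab},L_De_{ab}\rangle}.\tag{3.2}
$$

*(b) If $\Psi=s_{2k}^t$ with $2kt\in\{0,2,\dots,p\}$, and $0\le j\le q$, then*
$$
\tfrac12\mathbb E\,\Psi Q(\psi_j)\le\mathbb E\,\Psi\Big(\sum_{l=0}^{2j}s_ls_{2j-l}+\tfrac14s_{2j}\Big).
$$

*(c) Let $\Psi=1$ or $\Psi=m(X)^{q-1}$. If the derivatives of $\Phi\in C^2(\mathcal H)$ grow with degree at most $p$, then*
$$
\mathbb E\,\Psi\,\Phi''(X_1)[Y,Y]=\mathbb E\,\Psi\,\Phi'(X_1)[X_1].
$$

*Proof.* (a) Given the other matrices, $X_i$ is a centred Gaussian with covariance $N^{-2}L_i^{-1}$. Here $L_i$ is almost surely invertible on $\mathcal H$, since the integral is finite. The coordinates $y_r=\langle f_r,X_i\rangle$ are independent and $\Psi$ is even in each of them, so mixed terms vanish. Gaussian integration by parts gives
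$$
N^2\ell_r\,\mathbb E_i[\Psi y_r^2]=\mathbb E_i[\Psi+y_r\partial_r\Psi].
$$
Finally $y_r\partial_r\Psi\ge0$ and $\sum_ry_r\partial_r\Psi\le p\Psi$.

(b) Integrate by parts in $X_1$ along the field $B=X_1^{2j+1}-s_{2j+1}$. By symmetry in $X_2,\dots,X_D$ we have $\mathbb E\,\Psi\langle\nabla_1S,B\rangle=\frac12\mathbb E\,\Psi Q(\psi_j)$. The divergence of $B$ on $\mathcal H$ is $N^2\sum_ls_ls_{2j-l}-(2j+1)s_{2j}$. The derivative of the weight is
$$
2kt\,s_{2k}^{t-1}(s_{2k+2j}-s_{2k-1}s_{2j+1})\le2pN\,\Psi s_{2j}\le\tfrac14N^2\Psi s_{2j},
$$
because $|s_{2k-1}s_{2j+1}|\le s_{2k+2j}\le Ns_{2k}s_{2j}$.

(c) The expectation $\mathbb E\,\Psi\,\Phi(X_1\cos t+Y\sin t)$ is constant in $t$. Differentiate twice at $t=0$. ∎

Part (a) with $\Psi=1$, where all $\vartheta_r$ vanish, gives $\mathbb E\|\nabla_iS\|_2^2=\mathbb E\operatorname{tr}L_i=\mathbb E\,m$ and $\mathbb E\langle\nabla_iS,X_i\rangle=n/N^2$. Hence
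$$
0\le\mathbb E\|\nabla_iS-X_i\|_2^2=2\big(\mathbb E\,m-n/N^2\big).\tag{3.3}
$$
Moreover, if $G\ge0$ is continuous and homogeneous of degree $k\in[0,p]$, polar coordinates give
$$
\mathbb E[GS]=\frac{Dn+k}{4N^2}\,\mathbb EG\le\frac D2\,\mathbb EG .\tag{3.4}
$$

### 3.3 Basics on concentration

**Definition 3.3.** A random $Z\in\mathcal H^D$ is *$\beta$-concentrated* if its law is $O(D)\times U(N)$-invariant and every $1$-Lipschitz $f:\mathcal H^D\to\mathbb R$ satisfies
$$
\mathbb P(|f(Z)-\mathbb Ef(Z)|\ge t)\le2e^{-N^2t^2/\beta}\qquad\text{for all }t>0 .
$$

If $\tilde S-\frac\gamma2|\cdot|^2$ is convex, the law proportional to $e^{-N^2\tilde S}$ satisfies this inequality with $\beta=2/\gamma$; see [17]. We also use that the unit ball of a real normed space of dimension $k$ has a $\delta$-net with at most $(1+2/\delta)^k$ points.

## 4 Size of the matrices

In this section $D\ge3$ is arbitrary. We put $v=\|m(X)\|_{L^q(\mu)}$, which is finite by Theorem 3.1. We first bound the operator norm in terms of $v$, and then bound $v$.

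### 4.1 Large eigenvalues

The fluctuations of the other matrices pull a large eigenvalue of $X_1$ back. For $D\ge3$ this force exceeds the repulsion between eigenvalues.

**Lemma 4.1.** *We have $\big\|\,\|X_1\|^2\big\|_{L^q}\le Cv$.*

*Proof.* Let $u_0=1$ and $u_l=\|\frac1N\sum_a|x_a|^l\|_{L^{p/l}}$ for $1\le l\le p$. By Hölder's inequality, $u_l$ is log-convex in $l$ and $u_l^{1/l}$ is nondecreasing. By (3.3), $u_2\ge\frac34$, and hence $u_l\le\frac43u_{l+2}$. We claim that
$$
u_{2k}\le Cb_k,\qquad b_k:=\sum_{l=2}^{2k-2}u_lu_{2k-l},\qquad2\le k\le q .\tag{4.1}
$$

First let $k\ge65$. Put $t=q/k-1$ and $\hat{\mathbb E}\xi=u_{2k}^{-t}\,\mathbb E[s_{2k}^t\xi]$. Then $\hat{\mathbb E}s_{2k}=u_{2k}$, and Hölder's inequality gives $\hat{\mathbb E}|s_ls_{l'}|\le u_lu_{l'}$ for $l+l'\le2k$. As $s_1=0$, Lemma 3.2(b) yields
$$
\tfrac12\hat{\mathbb E}Q(\psi_k)\le\tfrac94u_{2k}+b_k,\qquad\hat{\mathbb E}Q(\psi_{k-2})\le Cb_k .\tag{4.2}
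$$

Let $\chi(x,y)=\sum_{l=0}^{2k-2}x^ly^{2k-2-l}\ge0$. The second derivative of $s_{2k}$ in direction $Y$ is $2kQ(\chi)$. Apply Lemma 3.2(c) with $\Psi=1$ and $\Phi=s_{2k}^{t+1}$, and drop the nonnegative term containing $(s_{2k}')^2$. This gives $\hat{\mathbb E}Q(\chi)\le u_{2k}$. Furthermore
$$
\max(|x|,|y|)^{2k-2}\le\tfrac1{64}\chi(x,y)+2^{16}\psi_{k-2}(x,y).
$$
To check this we may take $x=1$ and $|y|\le1$. If $y\ge1-2^{-8}$, then $\chi\ge128(1-2^{-8})^{128}\ge64$. Otherwise $\psi_{k-2}\ge2^{-16}$. It follows that
$$
\hat{\mathbb E}\,\tau(X_1^{2k-2}Y^2)\le\tfrac1{64}u_{2k}+Cb_k .\tag{4.3}
$$

We now bound $Q(\psi_k)$ from below. The set $I=\{(a,b):|x_b|<|x_a|/20\}$ is disjoint from its transpose, so
$$
\tfrac12Q(\psi_k)\ge\big(\tfrac{19}{20}\big)^2\frac1{N^2}\sum_IN|Y_{ab}|^2x_a^{2k+2}.
$$
Under $\hat{\mathbb E}$, (3.2) allows us to replace $N|Y_{ab}|^2$ by $1/\ell_{ab}$, where $\ell_{ab}=\langle e_{ab},L_De_{ab}\rangle$. Since $d\ge2$, we have on $I$
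$$
\ell_{ab}\le\tfrac14\big(\tfrac{21}{20}\big)^2x_a^2+r_{ab},\qquad r_{ab}=\frac1d\sum_{j=2}^d\big((X_j^2)_{aa}+(X_j^2)_{bb}\big).
$$
The inequality $x^4/\ell\ge8x^2-16\ell$ then gives
$$
\big(\tfrac{19}{20}\big)^2x_a^{2k+2}/\ell_{ab}\ge3x_a^{2k}-16\,x_a^{2k-2}r_{ab}.
$$
Outside $I$ we have $x_a^2\le400x_b^2$, so $N^{-2}\sum_Ix_a^{2k}\ge s_{2k}-400s_2s_{2k-2}$. Using the symmetry in $X_2,\dots,X_D$, Hölder's inequality and (4.3), we arrive at
$$
\tfrac12\hat{\mathbb E}Q(\psi_k)\ge3u_{2k}-Cb_k-16\,\hat{\mathbb E}\big[\tau(X_1^{2k-2}Y^2)+s_{2k-2}\tau(Y^2)\big]\ge\tfrac{11}4u_{2k}-Cb_k .
$$
Comparison with (4.2) proves (4.1) for $k\ge65$.

For $k=65$, log-convexity gives
$$
u_{130}\le Cb_{65}\le Cu_2u_{128}\le Cu_2^{65/64}u_{130}^{63/64},
$$
so $u_{130}\le Cu_2^{65}$. For $2\le k\le65$ we conclude $u_{2k}\le Cu_2^k\le Cb_k$. This completes the proof of (4.1).

By log-convexity, each term of $b_k$ with odd $l$ is at most the mean of its two neighbours. Thus $u_{2k}\le C\sum_{j=1}^{k-1}u_{2j}u_{2k-2j}$. Comparison with the Catalan numbers gives $u_{2k}\le(4C)^{k-1}u_2^k$. Since $\mathbb E\|X_1\|^p\le Nu_p$, we obtain
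$$
\big\|\,\|X_1\|^2\big\|_{L^q}\le Cu_2 .\tag{4.4}
$$

It remains to show $u_2\le Cv$. By Lemma 3.2(a), Cauchy–Schwarz and (3.1),
$$
\mathbb E_D\|a_1Y\|_2^2\ge\frac{(\operatorname{tr}a_1^2)^2}{\|a_1\|^2\operatorname{tr}L_D}\ge\frac{s_2^2}{2\|X_1\|^2m}.
$$
Lemma 3.2(b) with $j=0$ and $\Psi=s_2^q$ states that $\mathbb E\,s_2^q\|a_1Y\|_2^2\le\frac52u_2^q$. Therefore, by Cauchy–Schwarz, Hölder and (4.4),
$$
u_2^{2q}=(\mathbb Es_2^q)^2\le\mathbb E\Big[\frac{s_2^{q+2}}{\|X_1\|^2m}\Big]\,\mathbb E\big[s_2^{q-2}\|X_1\|^2m\big]\le Cu_2^{2q-1}v .\qquad∎
$$

### 4.2 The mean square

We estimate a double commutator in two ways, by integrating over two different matrices.

**Lemma 4.2.** *We have $v\le C$.*

*Proof.* Now let $\hat{\mathbb E}\xi=v^{1-q}\,\mathbb E[m^{q-1}\xi]$. This functional is $O(D)$-invariant, $\hat{\mathbb E}\|X_i\|_2^2=v$, and $\hat{\mathbb E}|\xi|\le\|\xi\|_{L^q}$. Put $L=L_D$ and $\rho=\frac1d\sum_{i\le d}\|X_i\|^2$. Then $\|L\|\le2\rho$, and $\hat{\mathbb E}\rho\le Cv$ by Lemma 4.1. Define
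$$
\Theta(B)=\frac1{d(d-1)}\sum_{i,j\le d}\big\|[[X_i,X_j],B]\big\|_2^2,\qquad\omega=\frac1{d(d-1)}\sum_{i,j\le d}\|[X_i,X_j]\|_2^2 .
$$

*Lower bound.* By symmetry, $\hat{\mathbb E}\Theta(Y)=\hat{\mathbb E}\|a_Da_1X_2\|_2^2$. Lemma 3.2(a) for $X_2$, (3.1) and Cauchy–Schwarz give
$$
\hat{\mathbb E}\Theta(Y)\ge\hat{\mathbb E}\frac{2\|X_1\|_2^2\|Y\|_2^2}{\|L_2\|}\ge\frac{2\big(\hat{\mathbb E}\|X_1\|_2\|Y\|_2\big)^2}{\hat{\mathbb E}\|L_2\|}.
$$
Let $B_\pm=(X_1\pm Y)/\sqrt2$. Then $\|B_+\|_2\|B_-\|_2\ge\frac12\big|\|X_1\|_2^2-\|Y\|_2^2\big|$, so
$$
\|X_1\|_2\|Y\|_2+\|B_+\|_2\|B_-\|_2\ge\tfrac12\big(\|X_1\|_2^2+\|Y\|_2^2\big).
$$
Rotation invariance yields $\hat{\mathbb E}\|X_1\|_2\|Y\|_2\ge v/2$. Since $\hat{\mathbb E}\|L_2\|\le Cv$, we get
$$
\hat{\mathbb E}\Theta(Y)\ge cv .\tag{4.5}
$$

*Upper bound.* Fix $\Lambda\ge1$. Let $\Pi$ be the orthogonal projection in $M_N(\mathbb C)$ onto the span of the eigenvectors $f_r\in\mathcal H$ of $L$ with $\ell_r\le\Lambda/\rho$. Put $\alpha=\operatorname{tr}\Pi$. Since $[[X_i,X_j],\cdot\,]=a_ia_j-a_ja_i$,
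$$
\Theta(f_r)\le\frac4{d(d-1)}\sum_{i,j\le d}\|a_ia_jf_r\|_2^2\le\frac{16d}{d-1}\|L\|\,\ell_r\le64\rho\,\ell_r .
$$
We use this when $\ell_r\le\Lambda/\rho$. For the other $r$ we use $\sum_r\Theta(f_r)=2N^2\omega$ and $\Theta(f_r)\le4N\omega$. Lemma 3.2(a) for $Y$ then gives
$$
\hat{\mathbb E}\Theta(Y)\le64\,\hat{\mathbb E}\big[\rho(\alpha+N^{-1})\big]+6\Lambda^{-1}\hat{\mathbb E}[\rho\omega].
$$
As $\omega\le8S/(d-1)$, (3.4) implies $\hat{\mathbb E}[\rho\omega]\le12\,\hat{\mathbb E}\rho$. Hence
$$
\hat{\mathbb E}\Theta(Y)\le64\,\hat{\mathbb E}[\rho\alpha]+C(N^{-1}+\Lambda^{-1})v .\tag{4.6}
$$

*The number of small eigenvalues.* Write $\alpha=N^{-2}\sum_{a,b}\Pi_{ab}$ with $\Pi_{ab}=\langle e_{ab},\Pi e_{ab}\rangle\in[0,1]$. Fix $\eta>0$ and let $\pi_a=\frac1N\#\{k:|x_k-x_a|\le1\}$. Three classes of pairs are easy to treat.

- The pairs with $a=b$ contribute at most $1/N$.
- The pairs with $|x_a-x_b|\le1$ and $\pi_a\le\eta$ contribute at most $\eta$.
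- The pairs with $|x_a-x_b|>1$ contribute at most $\operatorname{tr}(\Pi a_1^2)$. By symmetry in $X_1,\dots,X_d$, we have $\hat{\mathbb E}[\rho\operatorname{tr}(\Pi a_1^2)]=2\hat{\mathbb E}[\rho\operatorname{tr}(\Pi L)]\le2\Lambda$.

Let $J$ be the set of remaining pairs. On traceless matrices $\rho\Pi\le\Lambda L^{-1}$, so (3.2) gives
$$
\hat{\mathbb E}\Big[\frac\rho{N^2}\sum_J\Pi_{ab}\Big]\le\Lambda\,\hat{\mathbb E}\Big[\frac1N\sum_J|Y_{ab}|^2\Big].
$$

To bound the right-hand side, consider $\Phi(X_1)=\operatorname{tr}\varphi(a_1)$ with $\varphi(x)=\sqrt{1+x^2}$. The operator $a_1$ has eigenvectors $e_{ak}$ with eigenvalues $x_a-x_k$. The usual formula for the second derivative of a trace function reads
$$
\Phi''(X_1)[Y,Y]=\frac1{N^2}\sum_{a,k,b,l}\frac{\varphi'(x_a-x_k)-\varphi'(x_b-x_l)}{(x_a-x_k)-(x_b-x_l)}\,|\langle e_{ak},a_De_{bl}\rangle|^2,
$$
with $\varphi''$ in place of the quotient at equal arguments. All terms are nonnegative. Keep only those with $(a,b)\in J$, $k=l$ and $|x_k-x_a|\le1$. For these the scalar product equals $Y_{ab}$, and the quotient is at least $\min_{[-2,2]}\varphi''$. Thus
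$$
\Phi''(X_1)[Y,Y]\ge\frac{c\eta}N\sum_J|Y_{ab}|^2 .
$$
On the other hand, $\Phi'(X_1)[X_1]=\operatorname{tr}(a_1\varphi'(a_1))\le\sqrt{2s_2}$ and $\hat{\mathbb E}\sqrt{s_2}\le\sqrt v$. By Lemma 3.2(c) we conclude that
$$
\hat{\mathbb E}[\rho\alpha]\le C(\eta+N^{-1})v+2\Lambda+C\Lambda\eta^{-1}\sqrt v .
$$

Together with (4.5) and (4.6), this gives
$$
cv\le C(\eta+N^{-1}+\Lambda^{-1})v+C\Lambda+C\Lambda\eta^{-1}\sqrt v .
$$
Choose $\eta$ and $\Lambda^{-1}$ to be small absolute constants. For large $N$ the first term on the right is at most $cv/2$, and the claim follows. ∎

### 4.3 Uniform bound

**Theorem 4.3.** *There are absolute constants $C_0$, $N_0$ and $K\ge3$ such that for all $D\ge3$ and $N\ge N_0$, with $p=2\lfloor N/16\rfloor$,*
$$
\mathbb E\|X_i\|^p\le C_0^p,\qquad1-N^{-2}\le\mathbb E\,\tau(X_i^2)\le C_0^2,\qquad\mu(\|X\|_*^2>K)\le5^De^{-p}.
$$

*Proof.* The first two claims follow from Lemmas 4.1 and 4.2 and from (3.3). For each unit vector $\theta$, rotation invariance and Markov's inequality give $\mu(\|\sum_i\theta_iX_i\|>eC_0)\le e^{-p}$. A $\frac12$-net of $S^{D-1}$ yields the last claim with $K=\max(3,4e^2C_0^2)$. ∎

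**Remark 4.4.** The matrices in [12] are $(g^2N/2d)^{1/4}X_i$. So for every $D\ge3$ the extent of space-time has exact order $\sqrt g\,N^{1/4}$. Also $\mathbb E\|[X_1,X_2]\|_2^2=2n/N^2$ by (3.4). Hence commutators remain of the same order as products, in agreement with [12, 19].

## 5 Regularity of the stationary solution

We fix $K$ as in Theorem 4.3, so that $\gamma$ is an absolute constant. Our goal is to show that $\mu$ concentrates on $\mathcal G$ when $D$ is large.

### 5.1 Concentrated ensembles

**Lemma 5.1.** *For $\beta\ge1$ and $\varepsilon>0$ there is $D_1(\beta,\varepsilon)$ with the following property. Let $N\ge D\ge D_1$, and let $Z$ be $\beta$-concentrated with $\bar m=\mathbb E\,m(Z)\ge1/\beta$. Then, with probability at least $1-C_\beta e^{-N}$, the tuple $Z$ is $\varepsilon$-regular and $|m(Z)-\bar m|\le\varepsilon\bar m$.*

*Proof.* In this proof $C$ depends only on $\beta$, and each bound holds outside an event of probability $Ce^{-N}$.

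The symmetry group acts irreducibly on $\mathcal H^D$. So $Z$ is centred, with covariance $\bar m/n$ times the identity. Hence $\bar m\le C$ and
$$
\mathbb E\,Z_iBZ_j=\delta_{ij}\frac{\bar m}n\big(N^2\tau(B)-B\big).\tag{5.1}
$$
Let $U$ be a real-linear map into a Hilbert space, $s\ge1$ and $t=\|U\|\sqrt s/N$. Concentration of $|UZ|$ shows that, with probability at least $1-2e^{-s}$,
$$
\big||UZ|^2-\mathbb E|UZ|^2\big|\le C\big(t\,(\mathbb E|UZ|^2)^{1/2}+t^2\big).\tag{5.2}
$$

*Conditions (R4) and (R1).* For unit vectors $\xi\in\mathbb C^N$ and $\theta\in\mathbb R^D$, the variable $\sum_i\theta_i\xi^*Z_i\xi$ is centred and $\sqrt N$-Lipschitz. A union bound over nets of size $e^{CN}$ gives $\|Z\|_*\le C$.

Next use (5.2) with $UZ=D^{-1/2}(Z_i\xi)_i$ and $s=CN$, so that $t\le CD^{-1/2}$. A net in $\xi$ gives $\|A_Z-\bar m\|\le CD^{-1/2}$. In particular $|m(Z)-\bar m|\le CD^{-1/2}$.

*Condition (R2).* We first test on projections, in the spirit of the converse to the expander mixing lemma [4, 20]. Let
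$$
\mathsf b(B,B')=\tau(B\,\Gamma_Z(B'))-\bar m\,\tau(B)\tau(B'),
$$
and let $\mathcal K_r$ be the set of matrices $0\le B\le1$ of rank at most $r$. For $B,B'\in\mathcal K_r$ apply (5.1) and (5.2) with $UZ=D^{-1/2}(B^{1/2}Z_iB'^{1/2})_i$ and $s=CrN$. Here $t^2\le Cr/(DN)$ and $\mathbb E|UZ|^2\le Cr/N$. So, with probability at least $1-2e^{-s}$,
$$
|\mathsf b(B,B')|\le CD^{-1/2}r/N .\tag{5.3}
$$
Writing $B=VV^*$ with an $N\times r$ contraction $V$, we see that $\mathcal K_r$ has a $\frac18$-net of size $e^{CrN}$ in operator norm. If two elements of $\mathcal K_r$ are within distance $\frac18$, the positive and negative parts of their difference lie in $\frac18\mathcal K_r$. So the supremum of $|\mathsf b|$ is at most twice its maximum over the net. Thus (5.3) holds simultaneously for all $r$ and all $B,B'\in\mathcal K_r$.

Let $B,B'$ be projections with normalized traces $\sigma\le\sigma'$. Then $|\mathsf b(B,B')|\le CD^{-1/2}\sigma'$. Also $|\mathsf b(B,B')|\le C\sigma$, because $0\le\Gamma_Z(B')\le A_Z$. With $k(x,y)=\min(x,y)^{-1/4}\max(x,y)^{-3/4}$ we obtain
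$$
|\mathsf b(B,B')|\le CD^{-1/8}\sigma^{3/4}\sigma'^{1/4}\le CD^{-1/8}\int_0^\sigma\!\!\int_0^{\sigma'}k(x,y)\,dy\,dx .
$$
For general $B,B'\ge0$ we integrate this over their spectral projections. If $f,f'$ are their decreasing eigenvalue functions on $(0,1)$, then
$$
|\mathsf b(B,B')|\le CD^{-1/8}\iint k(x,y)f(x)f'(y)\,dx\,dy\le8CD^{-1/8}\|B\|_2\|B'\|_2 .
$$
The last step is Hilbert's inequality for kernels homogeneous of degree $-1$ [11, Theorem 319], whose constant is $\int_0^\infty k(1,y)y^{-1/2}dy=8$. Splitting into four positive parts extends the bound to all matrices.

*Condition (R3).* View $h=(h_1,\dots,h_D)$ as an $N\times D$ matrix, with unnormalized Schatten norms $\|\cdot\|_{S_1}$ and $\|\cdot\|_{S_2}$. Consider the Hermitian form
$$
\mathsf p(g,h)=\sum_{i,j}(Z_ig_j)^*(Z_jh_i).
$$
For matrices of rank one and norm one it is bounded by $2\|Z\|_*^2$. Hence $|\mathsf p(g,h)|\le C\|g\|_{S_1}\|h\|_{S_1}$.

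Let $\|h\|_{S_2}=1$, and obtain $g$ from $h$ by deleting the singular values above $D^{-1/4}$. Then $\|h-g\|_{S_1}\le D^{1/4}$ and $\|g\|_{S_1}\le\|h\|_{S_1}\le D^{1/2}$, so
$$
|\mathsf p(h,h)-\mathsf p(g,g)|\le CD^{3/4}.
$$
The matrix $g$ lies in the unit ball of the norm $\max(\|g\|_{S_2},D^{1/4}\|g\|)$.

For fixed $g$ in this ball put $U_\pm Z=(Z_ig_j\pm Z_jg_i)_{i,j}$. Then
$$
4\mathsf p(g,g)=|U_+Z|^2-|U_-Z|^2,\qquad\|U_\pm\|\le2\sqrt N D^{-1/4},\qquad\mathbb E|U_\pm Z|^2\le CD,
$$
and $\mathbb E\,\mathsf p(g,g)=\bar m\|g\|_{S_2}^2$ by (5.1). Now (5.2) with $s=CND$ gives $|\mathsf p(g,g)|\le CD^{3/4}$ on a $\frac1{16}$-net of the ball, which has size $e^{CND}$. By polarization the bound extends to the whole ball. Hence $|\mathsf p(h,h)|\le CD^{3/4}$.

Since $\bar m\ge1/\beta$, we have shown that for large $D$ all assertions hold with $CD^{-1/8}$ in place of $\varepsilon$. ∎

### 5.2 Comparison with a convex action

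The law $\mu$ has heavy tails [2], so Lemma 5.1 does not apply to it. The cubic estimate lets us compare it with a concentrated law.

**Proposition 5.2.** *For $0<\varepsilon\le2^{-12}/K$ there is $D_2(\varepsilon)$ such that the following holds for $D\ge D_2$ and $N$ large, depending on $D$. There is a $(2/\gamma)$-concentrated law $\nu$ with*
$$
\mu(\,\cdot\mid\mathcal G)=\nu(\,\cdot\mid\mathcal G),\qquad\mu(\mathcal G^c)+\nu(\mathcal G^c)\le e^{-N/10}.
$$

*Proof.* Lemma 5.1 for the Gaussian law with covariance $N^{-2}$ shows that $\mathcal G$ is not empty. Define
$$
\tilde S(X)=\max_{Z\in\mathcal G}\Big\{S(Z)+\langle\nabla S(Z),X-Z\rangle+\frac\gamma2|X-Z|^2\Big\},\qquad\nu\propto e^{-N^2\tilde S}dX .
$$
By Lemma 2.2,
$$
\tilde S\le S\ \text{ on }\mathcal B,\qquad\tilde S=S\ \text{ on }\mathcal G .\tag{5.4}
$$
The function $\tilde S-\frac\gamma2|\cdot|^2$ is invariant and convex, and it is $C\sqrt D$-Lipschitz by (2.2). In particular $\nu$ is $(2/\gamma)$-concentrated.

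We next locate $\bar m=\mathbb E_\nu m$. Let $\zeta(X)=\langle\nabla\tilde S(X),X\rangle/D$, which is defined almost everywhere. Integration by parts gives $\mathbb E_\nu\zeta=n/N^2$, while $|\zeta|\le C(\sqrt m+m)$. Thus $\bar m\ge c$, and Lemma 5.1 applies with an absolute $\beta$. Concentration also gives $\mathbb E_\nu\zeta^2\le C$.

Let $X$ be $\varepsilon$-regular. The map $t\mapsto\tilde S(tX)$ is even and convex, so $t\frac d{dt}\tilde S(tX)$ is nondecreasing for $t>0$. This map agrees with $S(tX)$ as long as $\frac12\le m(tX)\le2$. By (2.2) we therefore have
$$
m(X)\ge\tfrac54\ \Rightarrow\ \zeta(X)\ge\tfrac32,\qquad m(X)\le\tfrac34\ \Rightarrow\ \zeta(X)\le\tfrac23 .
$$
If $\bar m\ge\frac32$, Lemma 5.1 gives $\mathbb E_\nu\zeta\ge\frac32-o(1)$. If $\bar m\le\frac23$, it gives $\mathbb E_\nu\zeta\le\frac23+o(1)$. Both are impossible for large $N$. So $\frac23<\bar m<\frac32$, and Lemma 5.1 yields $\nu(\mathcal G^c)\le Ce^{-N}$.

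By (5.4) the two conditional laws agree, and
$$
\mu(\mathcal B\setminus\mathcal G)\le\frac{\int_{\mathcal B\setminus\mathcal G}e^{-N^2S}dX}{\int_{\mathcal G}e^{-N^2S}dX}\le\frac{\nu(\mathcal G^c)}{\nu(\mathcal G)} .
$$
Finally, if $2\varepsilon D\ge K$, then $\mu(\mathcal B^c)\le5^De^{-p}$ by Theorem 4.3. ∎

## 6 Stabilization

We now take $\varepsilon=2^{-12}/K$ and define the absolute constant
$$
D_0=\max\{D_2(\varepsilon),\ D_1(2+4/\gamma,\varepsilon),\ 1+1/\varepsilon\}.
$$
The argument of [3] then applies to (1.1).

**Theorem 6.1.** *Let $D\ge D_0$ and let $N$ be large, depending on $D$. Let $X$ and $Z$ solve (1.1) with the same noise, with initial conditions independent of it. Then almost surely*
$$
\limsup_{t\to\infty}\frac1t\log|X(t)-Z(t)|\le-\frac\gamma2 .
$$
*In particular, every such solution converges to the stationary one.*

*Proof.* Let $\kappa(X)=(\gamma+3+\|A_X\|)\mathbf 1_{\mathcal G^c}(X)$. Both parts of Lemma 2.2 together give
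$$
\frac12\frac d{dt}|X-Z|^2=-R(X,Z)-R(Z,X)\le\big(-\gamma+\kappa(X)+\kappa(Z)\big)|X-Z|^2 .
$$
By Grönwall's lemma and Birkhoff's theorem, the upper limit is at most $-\gamma+2\mathbb E_\mu\kappa$. By Theorem 4.3 and Proposition 5.2, $\mathbb E_\mu\kappa\le Ce^{-N/20}$. ∎

### 6.1 Result for the large-$N$ limit

The rate of contraction does not depend on $N$. We can therefore approximate the stationary solution by a fixed polynomial in the increments of the noise.

**Theorem 6.2.** *For every $D\ge D_0$ there is an $O(D)$-invariant tracial state $\tau_D$ on the polynomials in $D$ non-commuting self-adjoint variables such that, for every word $w$,*
$$
\lim_{N\to\infty}\mathbb E_\mu\big|\tau(w(X))-\tau_D(w)\big|^2=0,\qquad\operatorname{Var}_\mu\tau(w(X))=O(N^{-2}),\qquad|\tau_D(w)|\le C_0^{\deg w}.
$$
*As $D\to\infty$, $\tau_D(w)$ converges to the corresponding moment of a free family of standard semicircular variables.*

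*Proof.* Constants $C_D$ may depend on $D$ and $w$, but not on $N$ or on the discretization below. On $\mathcal G$ we have $\|X_i\|^2\le3D$. So $\nabla S$ and $\tau(w(\cdot))$ are bounded and Lipschitz on $\mathcal G$, with constants $C_D$.

*The variance.* Extend the real and imaginary parts of $\tau(w(\cdot))$ from $\mathcal G$ to bounded Lipschitz functions. Their variances under $\nu$ are at most $C_DN^{-2}$. Proposition 5.2 transfers this bound to $\mu$ on $\mathcal G$. The contribution of $\mathcal G^c$ is exponentially small, by Cauchy–Schwarz and Theorem 4.3.

*A polynomial scheme.* Let $\delta>0$ be small, depending on $D$, and put $T=\mathrm{id}-\delta\nabla S$. Lemma 2.2 gives
$$
|TX-TZ|^2\le(1-2\gamma\delta+C_D\delta^2)|X-Z|^2\le(1-\gamma\delta)|X-Z|^2\qquad\text{for }X,Z\in\mathcal G .\tag{6.1}
$$
For $k\ge1$ let $G^k=(W(k\delta)-W((k-1)\delta))/(N\sqrt\delta)$, and let $G^0$ be an independent copy. These are tuples of independent GUE matrices with their traces removed. Define
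$$
Z^0=G^0,\qquad Z^{k+1}=TZ^k+\sqrt{2\delta}\,G^{k+1}.
$$
Each $Z^k$ is a polynomial in $G^0,\dots,G^k$ whose coefficients do not depend on $N$. By Voiculescu's theorem [1, Theorem 5.4.2], normalized traces of polynomials in independent GUE matrices converge in probability to constants. Removing the traces, which tend to zero, does not affect this. So there are constants $c_{\delta,k}$ and $m_k$ with
$$
\tau(w(Z^k))\to c_{\delta,k},\qquad m(Z^k)\to m_k\qquad\text{in probability as }N\to\infty .
$$

*The scheme stays regular.* We show by induction that $m_k\in[\frac34,\frac54]$ and $\mathbb P(Z^k\in\mathcal G)\to1$. For $k=0$ this follows from $m_0=1$ and Lemma 5.1. Suppose it holds up to $k$.

By independence, $m(Z^{k+1})-m(TZ^k)\to2\delta$ in probability. Then (2.2) gives
$$
|m_{k+1}-m_k-2\delta(1-m_k^2)|\le8\varepsilon\delta m_k^2+C\delta^2\le\delta/4 .
$$
The increment is thus positive for $m_k\le\frac78$, negative for $m_k\ge\frac98$, and of size at most $2\delta\le\frac18$. Hence $m_{k+1}\in[\frac34,\frac54]$.

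By Kirszbraun's theorem, $T|_{\mathcal G}$ extends to $\mathcal H^D$ with Lipschitz constant $(1-\gamma\delta)^{1/2}$. Averaging over $O(D)\times U(N)$ makes the extension equivariant. Let $\tilde Z^j$ be the scheme built with this extension. By Cauchy–Schwarz, it is a Lipschitz function of $(G^0,\dots,G^j)$ with squared constant at most
$$
1+2\delta\sum_{i\ge0}(1-\gamma\delta)^i=1+2/\gamma .
$$
By Gaussian concentration, $\tilde Z^j$ is $(2+4/\gamma)$-concentrated. By the induction hypothesis, $\tilde Z^{k+1}=Z^{k+1}$ with probability tending to one. In particular $\mathbb E\,m(\tilde Z^{k+1})\ge\frac12$ for large $N$. Lemma 5.1 shows that $Z^{k+1}$ is $\varepsilon$-regular with probability tending to one, which completes the induction.

*Comparison with the stationary solution.* Let $X(t)$ solve (1.1) with $X(0)\sim\mu$ independent of $W$ and $G^0$. Then
$$
X((k+1)\delta)=TX(k\delta)+\sqrt{2\delta}\,G^{k+1}+r_k,\qquad r_k=\int_{k\delta}^{(k+1)\delta}\big(\nabla S(X(k\delta))-\nabla S(X(t))\big)\,dt .
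$$
Stationarity and Theorem 4.3 give $\mathbb E|X(t)-X(s)|^2\le C_D|t-s|$ for $|t-s|\le1$. Moreover
$$
|\nabla S(X)-\nabla S(X')|\le C_D\max_i\big(\|X_i\|^2+\|X_i'\|^2\big)\,|X-X'| .
$$
Hence $\mathbb E|r_k|\le C_D\delta^{3/2}$.

Let $\Omega_k$ be the event that $X(j\delta)$ and $Z^j$ lie in $\mathcal G$ for all $j\le k$. For fixed $\delta$ and $k$ its probability tends to one. Iterating (6.1) on this event yields
$$
\mathbb E\,\mathbf 1_{\Omega_k}|X(k\delta)-Z^k|\le C_D\big(e^{-\gamma\delta k/2}+\sqrt\delta\big).
$$
The law of $X(k\delta)$ is $\mu$, and $\tau(w(X))$ is bounded in $L^2(\mu)$ uniformly in large $N$. Therefore
$$
\limsup_{N\to\infty}\mathbb E_\mu\big|\tau(w(X))-c_{\delta,k}\big|\le C_D\big(e^{-\gamma\delta k/2}+\sqrt\delta\big).
$$
The right-hand side can be made arbitrarily small. So $\mathbb E_\mu\tau(w(X))$ is a Cauchy sequence in $N$, and we call its limit $\tau_D(w)$. Positivity, traciality, $O(D)$-invariance and the bound from Theorem 4.3 pass to the limit. The variance bound gives convergence in $L^2$.

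*Large $D$.* Put $\sigma_D=\tau_D(X_1^2)$. We have $\mathbb E\langle\nabla S,X\rangle=Dn/N^2$. Together with (2.2) and Proposition 5.2, this gives $|1-\sigma_D^2|\le4\varepsilon'\sigma_D^2$ for every $\varepsilon'\le\varepsilon$, once $D$ is large enough. So $\sigma_D\to1$.

Integration by parts gives the loop equation
$$
\mathbb E\,\tau(\nabla_iS\;w)=\sum_{w=w_1X_iw_2}\mathbb E\big[\tau(w_1)\tau(w_2)-N^{-2}\tau(w_1w_2)\big].
$$
Letting $N\to\infty$ and using (3.3), we find
$$
\Big|\tau_D(X_iw)-\sum_{w=w_1X_iw_2}\tau_D(w_1)\tau_D(w_2)\Big|\le C_0^{\deg w}\sqrt{2(\sigma_D-1)} .
$$
With right-hand side zero, this is the recursion that determines the moments of a free semicircular family. Induction on the degree finishes the proof. ∎

In particular, for $D\ge D_0$ expectations of products of traces factorize in the limit. The tensor $\tau(X_iX_j)$ converges in $L^2$ to $\sigma_D\delta_{ij}$, so rotational symmetry is not spontaneously broken.

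### 6.2 Comments on further cases

Section 4 needs only three matrices. A large value of $D$ is needed to make the terms without a sign in Lemma 2.2 small, and we have not optimized the constants. For $3\le D<D_0$, which includes $D=4$ and $D=10$, Theorem 4.3 gives tightness and shows that every limit point consists of bounded operators. Uniqueness of the limit remains open there. Our arguments do not cover the supersymmetric models, because the Pfaffian destroys the conditional Gaussian structure of Lemma 3.2(a).

## References

[1] G. W. Anderson, A. Guionnet, O. Zeitouni. *An Introduction to Random Matrices.* Cambridge University Press, 2010.

[2] P. Austing, J. F. Wheater. Convergent Yang–Mills matrix theories. *JHEP* 04 (2001) 019. arXiv:hep-th/0103159.

[3] L. A. Bianchi, D. Blömker, M. Yang. Additive noise destroys the random attractor close to bifurcation. arXiv:1603.05500.

[4] Y. Bilu, N. Linial. Lifts, discrepancy and nearly optimal spectral gap. *Combinatorica* 26 (2006).

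[5] H. Crauel, F. Flandoli. Additive noise destroys a pitchfork bifurcation. *J. Dynam. Differential Equations* 10 (1998).

[6] C.-P. Diez, D. Jekel. A tail bound for multi-matrix models with Lipschitz interaction. arXiv:2610.05660.

[7] F. Flandoli, B. Gess, M. Scheutzow. Synchronization by noise. *Probab. Theory Related Fields* 168 (2017).

[8] A. Guionnet, É. Maurel-Segala. Combinatorial aspects of matrix models. *ALEA* 1 (2006).

[9] A. Guionnet, É. Maurel-Segala. Matrix models at low temperature. arXiv:2210.05239.

[10] A. Guionnet, D. Shlyakhtenko. Free diffusions and matrix models with strictly convex interaction. *Geom. Funct. Anal.* 18 (2009).

[11] G. H. Hardy, J. E. Littlewood, G. Pólya. *Inequalities.* Second edition, Cambridge University Press, 1952.

[12] T. Hotta, J. Nishimura, A. Tsuchiya. Dynamical aspects of large $N$ reduced models. *Nucl. Phys. B* 545 (1999). arXiv:hep-th/9811220.

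[13] N. Ishibashi, H. Kawai, Y. Kitazawa, A. Tsuchiya. A large-$N$ reduced model as superstring. *Nucl. Phys. B* 498 (1997).

[14] D. Jekel. An elementary approach to free entropy theory for convex potentials. *Anal. PDE* 13 (2020).

[15] D. Jekel, E. A. Nikitopoulos, F. Parraud. Asymptotic expansion for transport maps between laws of multimatrix models. arXiv:2604.03213.

[16] V. Kazakov, I. Kostov, N. Nekrasov. D-particles, matrix integrals and KP hierarchy. *Nucl. Phys. B* 557 (1999).

[17] M. Ledoux. *The Concentration of Measure Phenomenon.* American Mathematical Society, 2001.

[18] W. Li, X. Su. Bootstrapping Yang–Mills matrix integrals. arXiv:2510.06704.

[19] A. Martina, H. Murali. On the strong coupling limit of Yang–Mills matrix models. arXiv:2607.21593.

[20] N. Ning. Projection discrepancy and collective tests for unital quantum channels. arXiv:2403.11454.

[21] G. Pisier. Quantum expanders and geometry of operator spaces. *J. Eur. Math. Soc.* 16 (2014).

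[22] X. Su. Free cumulants and the analytic trajectory bootstrap for Yang–Mills matrix integrals. arXiv:2611.38886.
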